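\documentclass[11pt]{amsart}
\usepackage{amssymb,bm}
\newcommand{\iso}{\cong}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\INT}{\mathbf{Int}}
\newcommand{\Den}{\mathrm{Den}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\mov}{\mathrm{mov}}
\newcommand{\len}{\mathrm{length}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\co}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
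\newcommand{\kk}{{\bm{k}}}
\newcommand{\ophi}{\overline{\varphi}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}
\title{A character formula for Kudla-Rapoport cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the Kudla-Rapoport intersection number of a hermitian lattice to a virtual representation of the unitary group of the lattice, and we determine this representation. Its Brauer character is the central derivative of a twisted Siegel series.
\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime $p$ and an unramified quadratic extension $\kk/\Q_p$, with ring of integers $\co_\kk$. Write $W$ for the ring of integers in the completed maximal unramified extension of $\kk$, set $\F=W/pW$, and let
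\[
\varphi,\ophi:\co_\kk\to W
\]
be the two embeddings.

Let $M$ be the unitary Rapoport-Zink space of signature $(n-1,1)$, recalled in \S\ref{s:RZ}. It is a regular formal $W$-scheme of dimension $n$. Attached to it is an $n$-dimensional hermitian space $V$ over $\kk$ containing no self-dual lattice. The group $\U(V)$ acts on $M$ and permutes the Kudla-Rapoport divisors $Z(x)\subset M$, which are indexed by the nonzero $x\in V$.

Throughout, $L\subset V$ is an $\co_\kk$-lattice of rank $n$ that is \emph{integral}, meaning that $L\subset L^\vee$. If $x_1,\ldots,x_n$ is a basis of $L$, then $Z(L)=Z(x_1)\cap\cdots\cap Z(x_n)$ is a proper scheme, often nonreduced and of positive dimension. One defines
\[
\Int(L)=\chi\big(M,\co_{Z(x_1)}\otimes^{\mathbf L}\cdots\otimes^{\mathbf L}\co_{Z(x_n)}\big)\in\Z .
\]
This is independent of the basis, by the linear invariance theorems of Terstiege \cite{Ter} and Howard \cite{How19}. Kudla and Rapoport \cite{KR} conjectured, and Li and Zhang \cite{LZ} proved, that it is the central derivative of the Siegel series of $L$.

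Linear invariance suggests that the compact group $\U(L)$ should act on the derived intersection, so that $\Int(L)$ is the dimension of a virtual representation. Our purpose is to construct this representation and compute it.

Let $\mathrm{Rep}(\U(L))$ be the Grothendieck group of finite length $W$-modules with an action of $\U(L)$ that is trivial on an open subgroup. In \S\ref{s:virtual} we attach to $L$, without choosing a basis, $\U(L)$-equivariant coherent sheaves $T_i(L)$ on $Z(L)$. The class
\[
\INT(L)=\sum_{i,j\ge0}(-1)^{i+j}\,[H^j(Z(L),T_i(L))]\in\mathrm{Rep}(\U(L))
\]
has virtual length $\Int(L)$.

Call $g\in\U(L)$ \emph{tame} if it has finite order prime to $p$. Fix an embedding of the group of prime-to-$p$ roots of unity of $W$ into $\C^\times$. If a tame $g$ acts on a finite length $W$-module $A$ with eigenspaces $A_\zeta$, its \emph{Brauer trace} is
\[
\Br(g,A)=\sum_\zeta \zeta\cdot\len_W(A_\zeta)\in\C .
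\]
As $\U(L)$ has an open pro-$p$ subgroup, every $p$-regular element of a finite continuous quotient lifts to a tame element. A class in $\mathrm{Rep}(\U(L))$ is therefore determined by its Brauer traces.

For tame $g$, the ring $R=\co_\kk[g]\subset\End_\kk(V)$ is \'etale over $\co_\kk$ and stable under the adjoint involution $*$. Decomposing the subring fixed by $*$ gives
\begin{equation}\label{R}
R=\prod_i R_i,\qquad R_i=\co_\kk\otimes_{\Z_p}\co_{F_i},
\end{equation}
with $F_i/\Q_p$ unramified, say of degree $f_i$. Every $g$-stable integral lattice $L'$ is an orthogonal sum of $R_i$-lattices $L'_i$. Let $t_i(L')$ be the minimal number of generators of the $R_i$-module $L_i'^\vee/L'_i$, and define the \emph{twisted Siegel series}
\begin{equation}\label{Den}
\Den(X,L,g)=\sum_{\substack{L\subset L'\subset L'^\vee\\ gL'=L'}}X^{\len_{\Z_p}(L'/L)}\prod_i\prod_{a=0}^{t_i(L')-1}\Big(1-\big((-p)^aX\big)^{f_i}\Big).
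\end{equation}
When $g=1$ this is the normalized Siegel series of $L$, written in the manner of Cho-Yamauchi \cite{CY}; see \cite[Theorem 3.5.1]{LZ}. In general it is the same expression for $L$ regarded as a hermitian lattice over $R$.

\begin{bigtheorem}\label{A}
Every tame $g\in\U(L)$ satisfies
\[
\Br(g,\INT(L))=-\frac{d}{dX}\Big|_{X=1}\Den(X,L,g).
\]
\end{bigtheorem}

From the character one can read off the representation. For an integral lattice $L'$ put $Q=L'^\vee/L'$ and
\[
\Omega(L')=\bigoplus_{a\ge1}Q[p^a]\big/\big(Q[p^{a-1}]+p\,Q[p^{a+1}]\big).
\]
Multiplying the hermitian form by $p^a$ on the $a$-th summand makes $\Omega(L')$ a nonzero nondegenerate hermitian space over $\F_{p^2}$, on which $\U(L')$ acts. Its dimension $t$ is the minimal number of generators of $Q$. The finite group $\U(\Omega(L'))$ has a cyclic maximal torus $T$ of order $p^t-(-1)^t$, described in Appendix \ref{s:DL}. Let $\rho(L')\in\mathrm{Rep}(\U(L'))$ be the reduction modulo $p$ of the pullback of the Deligne-Lusztig character $R_T(1)$.

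\begin{bigtheorem}\label{B}
In $\mathrm{Rep}(\U(L))$ we have
\[
\INT(L)=\sum_{L'}\Ind_{\U(L)\cap\U(L')}^{\U(L)}\,\rho(L'),
\]
where $L'$ runs over representatives for the $\U(L)$-orbits of integral lattices containing $L$.
\end{bigtheorem}

For example, suppose $n=2$ and $L$ has Gram matrix $\mathrm{diag}(p,p^2)$. The group $\U(L)$ acts on the two lines making up $\Omega(L)$ by characters whose ratio $\theta$ has order $p+1$. Exactly two integral lattices contain $L$, and Theorem \ref{B} refines the equality $\Int(L)=p+2$ to
\[
\INT(L)=1+(1+\theta+\cdots+\theta^p).
\]

Our last result shows that, once $N=\len_{\co_\kk}(L^\vee/L)$ is fixed, all of these characters come from a single smooth variety. The integer $N$ is odd. Let $\Omega$ be a nondegenerate hermitian space of dimension $N$ over $\F_{p^2}$. Extend the form to $\Omega\otimes\F$, linearly in one variable and Frobenius-linearly in the other. Let $S_N$ be the variety of subspaces $A\subset\Omega\otimes\F$ of dimension $(N+1)/2$ with $A^\perp\subset A$. This is a smooth projective Deligne-Lusztig variety of dimension $(N-1)/2$ for the group $\U(\Omega)$.

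\begin{bigtheorem}\label{C}
If $u\in\U(\Omega)$ is unipotent, with Jordan type given by the elementary divisors of $L^\vee/L$, then for $\ell\neq p$
\[
\Int(L)=\sum_j(-1)^j\,\Tr\big(u,H^j(S_N,\Q_\ell)\big).
\]
More generally, for tame $g$ the Brauer trace $\Br(g,\INT(L))$ is the Lefschetz number on $S_N$ of the element $\gamma(L,g)\in\U(\Omega)$ defined in \eqref{gamma}.
\end{bigtheorem}

Thus every Kudla-Rapoport intersection number on $M$ is the intersection number of a graph with the diagonal in $S_N\times S_N$.

\bigskip\noindent\textbf{Relation to earlier work.}
The case $g=1$ of Theorem \ref{A} is the theorem of Li-Zhang. We do not reprove it. It is an input to our argument, and we need it over all unramified extensions of $\Q_p$ of odd degree. Their formula has since been extended in several directions; see for example \cite{HLSY} for Kr\"amer models, \cite{Luo,CHLZ} for parahoric levels, and \cite{How26} for the spherical Hecke algebra. Those extensions are identities between numbers. We know of no earlier computation of the action of $\U(L)$.

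Howard \cite{How19} proves that the homology sheaves of the derived intersection are independent of the basis up to isomorphism. His isomorphisms are built one elementary operation at a time and are not asserted to satisfy a cocycle condition, so they do not immediately give a group action. We keep his key observation, that the obstruction to deforming $x$ is linear in $x$, and apply it to the normal cone of $Z(L)$. The result is a virtual structure sheaf in the sense of \cite{BF,Lee}. A basis-free treatment of special cycles by derived geometry is due to Madapusi \cite{Mad}.

Theorem \ref{C} has two antecedents. He-Li-Zhu \cite{HLZ} used Lefschetz numbers on $S_N$ to treat the minuscule case of the arithmetic fundamental lemma, and Feng-Yun-Zhang \cite{FYZ} expressed hermitian Siegel series over function fields through Springer theory. The kind of fixed locus that appears in \S\ref{s:fixed} was studied by Mihatsch \cite{Mih}, whose comparison theorem we use.

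Our results have two limitations. Unlike \cite{How19}, they say nothing when $\kk/\Q_p$ is ramified. They also determine only the alternating sum $\INT(L)$, not the individual cohomology groups.

\bigskip\noindent\textbf{The idea of the proof.}
A Lefschetz formula expresses the trace of $g$ as a sum over the components of the fixed locus $M^g$. Each term is a derived intersection on $M^g$ multiplied by a ratio of two Euler classes. The denominator comes from the normal bundle of $M^g$, and the numerator from those equations of $Z(L)$ that are not fixed by $g$.

Two things then happen. First, $g$ has the same eigenvalues on the two bundles, so the ratio drops out. Second, each component of $M^g$ is again a unitary Rapoport-Zink space, now over one of the fields $F_i$. The components that contribute are indexed by an embedding of $F_i$ and by self-dual lattices containing $L_j$ for all $j\ne i$. Adding up their contributions gives precisely the Leibniz rule for the derivative of \eqref{Den}.

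\section{Special cycles and their symmetries}\label{s:RZ}

Let $X_0$ be the canonical lift to $W$ of a supersingular $p$-divisible group $\bm X_0$ over $\F$ of dimension one, with an $\co_\kk$-action inducing $\varphi$ on the Lie algebra, and with a principal polarization. All Rosati involutions are required to induce conjugation on $\co_\kk$. Fix a principally polarized supersingular $p$-divisible group $\bm X$ over $\F$ with an $\co_\kk$-action of signature $(n-1,1)$. This means that the eigenspaces $\Lie(\bm X)_\varphi$ and $\Lie(\bm X)_{\ophi}$ have dimensions $n-1$ and $1$.

For a $W$-scheme $S$ on which $p$ is locally nilpotent, $M(S)$ is the set of isomorphism classes of pairs $(X,\varrho)$, where
\begin{itemize}
\item $X$ is a principally polarized $p$-divisible group over $S$ with an $\co_\kk$-action of signature $(n-1,1)$,
\item $\varrho$ is an $\co_\kk$-linear quasi-isogeny from $X$ to $\bm X$ over $S\otimes_W\F$ preserving the polarizations.
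\end{itemize}
This functor is represented by a separated formal scheme, locally formally of finite type and formally smooth of relative dimension $n-1$ over $W$; see \cite{KR} and \cite[\S2]{LZ}. It is one connected component of the space considered in \cite{How19}.

The space $V=\Hom_{\co_\kk}(\bm X_0,\bm X)[1/p]$ has the hermitian form $h(x,y)=y^*x\in\kk$, where $y^*$ is the adjoint of $y$. Its determinant has odd valuation. The divisor $Z(x)$ is the locus where $\varrho^{-1}x$ lifts to a homomorphism $X_0\to X$. By \cite[Lemma 2.10.1]{LZ}, $Z(L)$ is a proper scheme over $W$ on which $p$ is nilpotent.

Identify $\U(V)$ with the group of $\co_\kk$-linear self-quasi-isogenies of $\bm X$ preserving the polarization. It acts on $M$ by $g(X,\varrho)=(X,g\varrho)$, and $gZ(x)=Z(gx)$. The terms of the Hodge sequence
\[
0\to\Fil(X)\to D(X)\to\Lie(X)\to0
\]
of the universal object are equivariant vector bundles. So is the line bundle $\omega$ defined by
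\[
\omega^{-1}=\underline{\Hom}\big(\Fil(X_0),\Lie(X)_{\ophi}\big).
\]
Grothendieck-Messing theory gives an equivariant isomorphism
\begin{equation}\label{cotangent}
\Omega^1_{M/W}\iso\Fil(X)_{\ophi}\otimes\Lie(X)_{\ophi}^{-1}.
\end{equation}

\begin{proposition}\label{prop:conormal}
Let $I\subset\co_M$ be the ideal of $Z(L)$, and set
\[
E_L=(L\otimes_{\co_\kk,\ophi}W)\otimes_W\omega|_{Z(L)}.
\]
There is a $\U(L)$-equivariant surjection $E_L\to I/I^2$. For nonzero $x\in L$, the induced map $\omega|_{Z(L)}\to I/I^2$ is the composition of an isomorphism $\omega|_{Z(L)}\iso I_{Z(x)}\otimes\co_{Z(L)}$ with the natural map.
\end{proposition}

\begin{proof}
Let $\widetilde Z$ be the subscheme defined by $I^2$. The homomorphism $x:X_0\to X$ over $Z(L)$ induces a map $D(X_0)\to D(X)$ over $\widetilde Z$. As $\co_\kk$ acts on $\Fil(X_0)$ through $\ophi$, we obtain a map $\Fil(X_0)\to\Lie(X)_{\ophi}$ over $\widetilde Z$. It vanishes on $Z(L)$, so it may be viewed as a map $\omega|_{Z(L)}\to I/I^2$. The construction is additive and $\ophi$-linear in $x$, and is compatible with the action of $\U(L)$.

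The same construction over $Z(x)$ is Howard's obstruction section, which generates $I_{Z(x)}/I_{Z(x)}^2$; see \cite[\S4]{How19}. Since $Z(x)$ is a Cartier divisor, this is an isomorphism of line bundles $\omega|_{Z(x)}\iso I_{Z(x)}/I_{Z(x)}^2$. Restricting to $Z(L)$ proves the second claim. Surjectivity follows, as the ideals $I_{Z(x)}$ generate $I$.
\end{proof}

Now let $F$ be any finite extension of $\Q_p$, with residue field of order $q$, and let $K/F$ be the unramified quadratic extension. Replacing $p$-divisible groups by strict $\co_F$-modules gives the \emph{relative} Rapoport-Zink space $M_{K/F,m}$ of signature $(m-1,1)$, for any $m\ge1$. It is regular of dimension $m$. Its space of special homomorphisms is the $m$-dimensional hermitian space over $K$ whose determinant has odd valuation, and nonzero vectors again define Cartier divisors \cite[\S2]{LZ}.

For any integral hermitian $\co_K$-lattice $\Lambda$, let $\Den_{K/F}(X,\Lambda)$ be its normalized Siegel series. This is the polynomial interpolating the normalized densities of representations of $\Lambda$ by self-dual lattices.

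\begin{theorem}[Li-Zhang {\cite[Theorems 3.5.1 and 1.2.1]{LZ}}]\label{thm:LZ}
We have
\begin{equation}\label{CY}
\Den_{K/F}(X,\Lambda)=\sum_{\Lambda\subset\Lambda'\subset\Lambda'^\vee}X^{\len_{\co_F}(\Lambda'/\Lambda)}\prod_{a=0}^{t(\Lambda')-1}\big(1-(-q)^aX\big),
\end{equation}
where $t(\Lambda')$ is the minimal number of generators of $\Lambda'^\vee/\Lambda'$. If $\Lambda$ is a full rank lattice of special homomorphisms for $M_{K/F,m}$, its intersection number is
\[
\Int_{K/F}(\Lambda)=-\frac{d}{dX}\Big|_{X=1}\Den_{K/F}(X,\Lambda).
\]
\end{theorem}

\section{Virtual structure sheaves}\label{s:virtual}

Let $\cM$ be a separated formal scheme, locally formally of finite type over $W$, with an action of a group $\Gamma$. Let $Z\subset\cM$ be a $\Gamma$-stable closed subscheme, with ideal $I$, that is proper over $W/p^bW$ for some $b$. Suppose we are given an equivariant vector bundle $E$ on $Z$ and an equivariant surjection
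\[
E\to I/I^2.
\]
This makes $\gr=\bigoplus_{d\ge0}I^d/I^{d+1}$ a graded quotient of $\Sym(E)$.

Write $K'_\Gamma(Z)$ for the Grothendieck group of equivariant coherent sheaves on $Z$. Equivariant vector bundles on $Z$ act on it by tensor product. An equivariant coherent $\co_\cM$-module killed by a power of $I$ also has a class in $K'_\Gamma(Z)$, by d\'evissage.

\begin{definition}
The \emph{virtual structure sheaf} is
\[
\vir(\cM,E)=\sum_i(-1)^i\big[\Tor_i^{\Sym(E)}(\gr,\co_Z)\big]\in K'_\Gamma(Z).
\]
\end{definition}

\begin{lemma}\label{lem:hilbert}
If $B=\bigoplus_{d\geq 0} B_d$ is an equivariant finitely generated graded $\Sym(E)$-module, then
\begin{equation}\label{difference}
\sum_j(-1)^j\,[\wedge^jE]\cdot[B_{d-j}]=0\qquad\text{for }d\gg0.
\end{equation}
Moreover,
\begin{equation}\label{samuel}
\vir(\cM,E)=\sum_j(-1)^j\,[\wedge^jE]\cdot[\co_\cM/I^{d-j}]\qquad\text{for }d\gg0.
\end{equation}
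\end{lemma}

\begin{proof}
The sheaves $\Tor_i^{\Sym(E)}(B,\co_Z)$ are the homology of the Koszul complex $\wedge^\bullet E\otimes B$. They are finitely generated over $\Sym(E)$ and killed by $E$. Hence they are coherent on $Z$ and vanish in large degrees. The degree $d$ part of the Koszul complex has terms $\wedge^jE\otimes B_{d-j}$, which proves \eqref{difference}. For \eqref{samuel}, take $B=\gr$ and add the Euler characteristics of the parts of degree less than $d$.
\end{proof}

The first part of the next proposition is Serre's comparison of Koszul homology with Hilbert-Samuel multiplicities \cite[Chapter IV]{Ser}, written for sheaves.

\begin{proposition}\label{prop:koszul}
Take $\Gamma$ trivial. Suppose $Z$ is the intersection of Cartier divisors $D_1,\ldots,D_r$, and $E=\bigoplus_a I_{D_a}\otimes\co_Z$ with its natural map to $I/I^2$.
\begin{enumerate}
\item If $C$ is the tensor product of the complexes $(I_{D_a}\to\co_\cM)$, then
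\[
\vir(\cM,E)=\sum_i(-1)^i[H_i(C)].
\]
\item If the completed local rings of $\cM$ at closed points have dimension $r$, then $\vir(\cM,E)$ is a $\Z$-linear combination of classes of closed points.
\end{enumerate}
\end{proposition}

\begin{proof}
Filter $C$ by the subcomplexes $C^{(d)}$ with terms $I^{d-j}C_j$, where nonpositive powers of $I$ mean $\co_\cM$. The associated graded complex is $\wedge^\bullet E\otimes\gr$, which is exact in large degrees. Thus for $d\gg0$ and all $e\ge0$ the map
\[
H_i(C^{(d+e)})\to H_i(C^{(d)})
\]
is an isomorphism. By the Artin-Rees lemma, its image lies in $I\cdot H_i(C^{(d)})$ once $e$ is large. Nakayama's lemma shows that $C^{(d)}$ is exact at the points of $Z$. Away from $Z$ it agrees with $C$, which is exact there. We may therefore compute the Euler characteristic of $C$ from the terms of $C/C^{(d)}$, and this gives the right side of \eqref{samuel}. This proves (1).

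For (2), view $\gr$ as a coherent sheaf on $\Spec(\Sym(E))$. Its support has dimension at most $r$. Indeed, every component of the support contains a closed point of the zero section, and a noetherian local ring has the same dimension as its associated graded rings.

The class $\vir(\cM,E)$ is obtained from $[\gr]$ by $r$ successive derived restrictions, each to the zero locus of a coordinate $t:\mathcal L\to\co$, where $\mathcal L$ is one of the given summands of $E$. It is enough to see that each restriction lowers the dimension filtration on the Grothendieck group by one. Let $Y$ be an integral closed subscheme. If $t|_Y\neq0$, the class $[\co_Y]$ is sent to the class of a divisor on $Y$. If $t|_Y=0$, it is sent to $[\co_Y]-[\mathcal L|_Y]$, which is also a combination of sheaves of smaller dimension.
\end{proof}

Return to the cycle $Z(L)\subset M$. Using Proposition \ref{prop:conormal}, define
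\[
T_i(L)=\Tor_i^{\Sym(E_L)}(\gr,\co_{Z(L)}).
\]

\begin{proposition}
An open subgroup of $\U(L)$ acts trivially on all of the modules $H^j(Z(L),T_i(L))$. The resulting class $\INT(L)\in\mathrm{Rep}(\U(L))$ has virtual length $\Int(L)$.
\end{proposition}

\begin{proof}
Choose $d$ so that the $T_i(L)$ are concentrated in degrees less than $d$. Let $S\subset M$ be the scheme defined by $I^d$, and choose $b\ge1$ with $p^b=0$ on $S$. By rigidity, every element of $\End_\kk(V)$ defines a quasi-endomorphism of $X$ over $S$. As $S$ is quasi-compact, some $\Z_p$-lattice $\mathfrak a\subset\End_\kk(V)$ consists of endomorphisms. An element of $\U(L)\cap(1+p^b\mathfrak a)$ is then an automorphism of $X$ acting trivially on $\Lie(X)$, so it acts trivially on $S$ and on $\omega|_S$. If it also acts trivially on $L/p^bL$, it acts trivially on $T_i(L)$. This proves the first claim. The second follows from Propositions \ref{prop:conormal} and \ref{prop:koszul}(1).
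\end{proof}

\section{A Lefschetz formula}\label{s:lefschetz}

We need a version of virtual localization \cite{GP,Qu} for a finite group acting on a formal scheme in mixed characteristic. Formula \eqref{samuel} allows a short direct proof.

Keep the setting of \S\ref{s:virtual}. Assume that $\cM$ is formally smooth over $W$, and that $\Gamma=\langle g\rangle$ is finite of order prime to $p$. The action on the completed local ring at a fixed closed point can be diagonalized. Hence the fixed locus $\cM^g$ is formally smooth, and its conormal bundle $\cN$ is the sum of the nontrivial eigenspaces of $g$ in $\Omega^1_{\cM/W}|_{\cM^g}$.

The ideal of $Z^g=Z\cap\cM^g$ in $\cM^g$ is $J=I\co_{\cM^g}$. Write
\[
E|_{Z^g}=E^\fix\oplus E^\mov,
\]
separating the trivial eigenspace from the others. As $g$ acts trivially on $J/J^2$, the map $E^\fix\to J/J^2$ is surjective, and $\vir(\cM^g,E^\fix)$ is defined.

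For $Y=Z$ or $Z^g$, set $G(Y)=K'_\Gamma(Y)\otimes_{\mathrm{Rep}(\Gamma)}\C$, where $\mathrm{Rep}(\Gamma)\to\C$ is the Brauer trace of $g$. The alternating sum of Brauer traces on cohomology is a linear map $\chi_g:G(Y)\to\C$.

For an equivariant bundle $A$ on $Z^g$ put $\lambda(A)=\sum_j(-1)^j[\wedge^jA]$. On each connected component of $Z^g$, multiplication by $\lambda(A)$ is the sum of the scalar
\begin{equation}\label{scalar}
\prod_\zeta(1-\zeta)^{\mathrm{rank}(A_\zeta)}
\end{equation}
and an operator that lowers the dimension filtration. In particular $\lambda(\cN)$ acts invertibly on $G(Z^g)$.

\begin{theorem}\label{thm:lefschetz}
We have
\[
\chi_g\big(\vir(\cM,E)\big)=\chi_g\Big(\lambda(\cN)^{-1}\lambda(E^\mov)\cdot\vir(\cM^g,E^\fix)\Big).
\]
\end{theorem}

\begin{proof}
Let $\iota_*:G(Z^g)\to G(Z)$ be pushforward, and define $\iota^*:G(Z)\to G(Z^g)$ by
\[
\iota^*[\mathcal F]=\sum_a(-1)^a\big[\Tor_a^{\co_\cM}(\mathcal F,\co_{\cM^g})\big].
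\]
The sum is finite, as $\cM^g\to\cM$ is a regular immersion. The formula is additive on all sheaves killed by a power of $I$, so it is compatible with d\'evissage. It also commutes with multiplication by vector bundles on $Z$.

If $\mathcal F$ is an $\co_{\cM^g}$-module, the $a$-th Tor sheaf is $\mathcal F\otimes\wedge^a\cN$. Thus $\iota^*\iota_*=\lambda(\cN)$. The group $\Gamma$ is diagonalizable over $W$, and Thomason's concentration theorem \cite[Th\'eor\`eme 2.1]{Tho}, applied to the scheme $Z$, says that $\iota_*$ is an isomorphism. It follows that every $\alpha\in G(Z)$ satisfies $\alpha=\iota_*(\lambda(\cN)^{-1}\iota^*\alpha)$. It remains to prove
\begin{equation}\label{restriction}
\iota^*\vir(\cM,E)=\lambda(E^\mov)\cdot\vir(\cM^g,E^\fix).
\end{equation}

Fix $a\ge1$, and consider
\[
B=\bigoplus_{d\ge0}B_d,\qquad B_d=\Tor_a^{\co_\cM}(\co_\cM/I^d,\co_{\cM^g}).
\]
This is a graded module over the Rees algebra $\bigoplus I^d$. It is finitely generated, because it embeds in $\Tor_{a-1}^{\co_\cM}(\bigoplus I^d,\co_{\cM^g})$.

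We claim that $B$ is killed by a power of $I$, acting in degree zero. Locally, choose a resolution $(P_\bullet,\partial)$ of $\co_{\cM^g}$ by finite free modules. By Artin-Rees there is a $c$ such that
\[
I^{d+c}P_{a-1}\cap\partial P_a\subset I^d\,\partial P_a
\]
for all $d$. If $z\in P_a$ and $\partial z\in I^{d+c}P_{a-1}$, then exactness of $P_\bullet$ gives $z\in I^dP_a+\partial P_{a+1}$. In other words, the transition map $B_{d+c}\to B_d$ is zero. Multiplication on $B_d$ by a section of $I^c$ factors through this map, so it too is zero. As $Z$ is quasi-compact, one $c$ works everywhere, proving the claim.

Thus $B$ has the finite filtration $B\supset IB\supset I^2B\supset\cdots$. Its quotients are equivariant finitely generated graded modules over $\gr\otimes\co_{Z^g}$, and hence over $\Sym(E|_{Z^g})$. Applying \eqref{difference} to each quotient gives
\[
\sum_j(-1)^j[\wedge^jE]\cdot[B_{d-j}]=0\qquad\text{for }d\gg0.
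\]
Consequently the higher Tor sheaves contribute nothing when $\iota^*$ is applied to \eqref{samuel}. For $d\gg0$ we are left with
\begin{align*}
\iota^*\vir(\cM,E)&=\sum_j(-1)^j[\wedge^jE]\cdot[\co_{\cM^g}/J^{d-j}]\\
&=\sum_k(-1)^k[\wedge^kE^\mov]\sum_j(-1)^j[\wedge^jE^\fix]\cdot[\co_{\cM^g}/J^{d-k-j}].
\end{align*}
By \eqref{samuel} for $\cM^g$, each inner sum is $\vir(\cM^g,E^\fix)$. This proves \eqref{restriction}.
\end{proof}

\section{The fixed locus}\label{s:fixed}

Fix a tame $g\in\U(L)$. The decomposition \eqref{R} gives orthogonal decompositions $V=\bigoplus V_i$ and $L=\bigoplus L_i$. Set $K_i=\kk\otimes_{\Q_p} F_i$. This is the unramified quadratic extension of $F_i$ if $f_i$ is odd, and is $F_i\times F_i$ if $f_i$ is even. There is a unique $K_i$-hermitian form $h_i$ on $V_i$ with $h=\Tr_{K_i/\kk}\circ h_i$. As $R_i$ is \'etale over $\co_\kk$, an $R_i$-lattice has the same dual for $h$ and for $h_i$.

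There is a partition $\mu_i$ such that
\begin{equation}\label{type}
L_i^\vee/L_i\iso\bigoplus_{a\in\mu_i}R_i/p^aR_i.
\end{equation}
(When $f_i$ is even, the two halves of this module are dual to each other, so they have the same elementary divisors.) The $\co_\kk$-length of \eqref{type} is $f_i|\mu_i|$. Call the index $i$ \emph{odd} if this number is odd. In that case $V_i$ contains no self-dual lattice, $K_i$ is a field, and the determinant of $h_i$ has odd valuation. As $\sum f_i|\mu_i|$ is odd, there is at least one odd index.

We need the following special case of Mihatsch's comparison between absolute and relative Rapoport-Zink spaces.

\begin{theorem}[Mihatsch {\cite[\S3]{Mih}}]\label{thm:mih}
Let $F/\Q_p$ be unramified of odd degree, set $K=\kk\otimes F$, and let $\psi:\co_K\to W$ extend $\ophi$. Over a $W$-scheme on which $p$ is locally nilpotent, consider
\begin{enumerate}
\item supersingular $p$-divisible groups $Y$ with $\co_K$-action, such that $\Lie(Y)_\tau=0$ for every $\tau\ne\psi$ extending $\ophi$,
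\item supersingular strict $\co_F$-modules with $\co_K$-action, the base being an $\co_F$-scheme by way of $\psi$.
\end{enumerate}
In both cases the objects carry principal polarizations inducing the conjugation of $K/F$, and the morphisms are all $\co_K$-linear homomorphisms. These two categories are equivalent. The equivalence is compatible with base change and with adjoints. It preserves the rank over $\co_K$ and the rank of $\Lie_\psi$.
\end{theorem}

\begin{proposition}\label{prop:fixed}
If more than one index is odd, then $M^g$ is empty. If $i$ is the only odd index, then
\[
M^g=\bigsqcup_{\Lambda,\psi}M(\Lambda,\psi).
\]
Here $\Lambda=(\Lambda_j)_{j\ne i}$ runs over the collections of self-dual $R_j$-lattices $\Lambda_j\subset V_j$, and $\psi:R_i\to W$ runs over the $f_i$ extensions of $\ophi$. The pieces have the following properties.
\begin{enumerate}
\item Over $M(\Lambda,\psi)$, the ring $R$ acts on $X$, and acts on $\Lie(X)_{\ophi}$ through $\psi$.
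\item If $j\neq i$ and $x\in V_j$ is nonzero, then $Z(x)$ contains $M(\Lambda,\psi)$ when $x\in\Lambda_j$, and is disjoint from it otherwise.
\item Let $m=\dim_{K_i}V_i$. There is an isomorphism $M(\Lambda,\psi)\iso M_{K_i/F_i,m}$, and an isometry of $(V_i,h_i)$ with the space of special homomorphisms of the latter, under which $Z(x)\cap M(\Lambda,\psi)$ is the Kudla-Rapoport divisor of $x$ for every nonzero $x\in V_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
A point $(X,\varrho)\in M(S)$ is fixed by $g$ exactly when $\varrho^{-1}g\varrho$ lifts to an automorphism of $X$, that is, when $R$ acts on $X$. In this case $X=\prod X_j$ is a product of principally polarized groups, with $R_j$ acting on $X_j$. Assume $S$ is connected. As $R$ is \'etale, it acts on the line bundle $\Lie(X)_{\ophi}$ through a single homomorphism $\psi:R\to W$ extending $\ophi$. This factors through a unique $R_i$.

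For $j\ne i$ we have $\Lie(X_j)_{\ophi}=0$ and $\Fil(X_j)_\varphi=0$. By Grothendieck-Messing theory such a group deforms uniquely, together with its $\co_\kk$-action and polarization. Over $\F$, the signature condition forces its Dieudonn\'e module to be stable under the slope zero operator $p^{-1}\mathrm{Frob}^2$. The module is therefore generated by the invariants of this operator, so the group is $\bm X_0\otimes_{\co_\kk}\Lambda_j$ for a lattice $\Lambda_j\subset V_j$. The polarization is principal exactly when $\Lambda_j$ is self-dual, and $R_j$ acts exactly when $\Lambda_j$ is $R_j$-stable. The moduli space of the factors $X_j$ is thus a disjoint union of copies of $\Spf(W)$, indexed by the self-dual $R_j$-lattices, with universal objects $X_0\otimes\Lambda_j$.

In particular no $j\neq i$ is odd. This proves the first assertion, the decomposition of $M^g$, and properties (1) and (2). The piece $M(\Lambda,\psi)$ is the moduli space of the remaining factor $X_i$, which belongs to the first category of Theorem \ref{thm:mih}.

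The group $X_0'=X_0\otimes_{\co_\kk}R_i$, polarized using the self-dual form $\Tr_{K_i/\kk}(ab^*)$, is an object of the same category. It has rank one and $\Lie_\psi=0$, so it corresponds to the canonical lift used to define the divisors on $M_{K_i/F_i,m}$. Over any base,
\begin{equation}\label{adjunction}
\Hom_{\co_\kk}(X_0,X_i)=\Hom_{R_i}(X_0',X_i).
\end{equation}
If $x,y$ on the left correspond to $x',y'$ on the right, then $y^*x=\Tr_{K_i/\kk}(y'^*x')$. The hermitian form on the right is therefore $h_i$.

Let $\bm Y$ be the object of the first category corresponding to the framing object of $M_{K_i/F_i,m}$. The hermitian space $\Hom_{R_i}(X'_{0,\F},\bm Y)[1/p]$ has dimension $m$ and determinant of odd valuation, so it is isometric to $(V_i,h_i)$. Both $\bm Y$ and the $i$-th isogeny factor of $\bm X$ are isogenous to the tensor product of $X'_{0,\F}$ with a lattice in their space of special homomorphisms. A choice of isometry thus gives an $R_i$-linear quasi-isogeny between them preserving polarizations. We may therefore use $\bm Y$ as the framing object for $X_i$. Theorem \ref{thm:mih} now gives the isomorphism in (3), and \eqref{adjunction} matches the divisors.
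\end{proof}

\begin{lemma}\label{lem:weights}
Over $Z(L)\cap M(\Lambda,\psi)$ we have
\[
E_L^\fix=(L_i\otimes_{R_i,\psi}W)\otimes_W\omega.
\]
The element $g$ has the same eigenvalues, with the same multiplicities, on $E_L^\mov$ and on the conormal bundle $\cN$ of $M^g$.
\end{lemma}

\begin{proof}
Let $\tau$ run over the homomorphisms $R\to W$ extending $\ophi$, and let $m_\tau$ be the rank of $L\otimes_{R,\tau}W$. The roots of unity $\tau(g)$ are distinct, as $g$ generates $R$ over $\co_\kk$.

At a fixed point, $\varrho^{-1}g\varrho$ is the isomorphism from $(X,g\varrho)$ to $(X,\varrho)$. The equivariant action of $g$ on the Hodge sequence is therefore its action as an element of $R$. In particular $g$ acts on $\omega$ by $\psi(g)^{-1}$. Its eigenvalues on $E_L$ are thus $\tau(g)/\psi(g)$, with multiplicities $m_\tau$. This proves the first claim.

At a geometric point, $X$ is $R$-linearly isogenous to $X_0\otimes_{\co_\kk}L$, so $D(X)_\tau$ has rank $m_\tau$. Hence $\Fil(X)_\tau$ has rank $m_\tau$ for $\tau\ne\psi$, and rank $m_\psi-1$ for $\tau=\psi$. By \eqref{cotangent}, the nontrivial eigenvalues of $g$ on $\Omega^1_{M/W}$ are again $\tau(g)/\psi(g)$ for $\tau\ne\psi$, with multiplicities $m_\tau$.
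\end{proof}

\section{The character formula}\label{s:character}

Keep the notation of \S\ref{s:fixed}, and let $\nu_j$ be the number of self-dual $R_j$-lattices containing $L_j$.

\begin{theorem}\label{thm:trace}
If more than one index is odd, then $\Br(g,\INT(L))=0$. If $i$ is the only odd index, then
\[
\Br(g,\INT(L))=f_i\cdot\Int_{K_i/F_i}(L_i)\cdot\prod_{j\ne i}\nu_j.
\]
\end{theorem}

\begin{proof}
By definition, $\Br(g,\INT(L))=\chi_g(\vir(M,E_L))$. We compute this with Theorem \ref{thm:lefschetz} and Proposition \ref{prop:fixed}. In the first case the fixed locus is empty, and the trace is zero.

In the second case, a piece $M'=M(\Lambda,\psi)$ is disjoint from $Z(L)$ unless $L_j\subset\Lambda_j$ for all $j\ne i$. There are $f_i\prod_{j\neq i}\nu_j$ pieces satisfying this condition, and we must show that each contributes $\Int_{K_i/F_i}(L_i)$.

Choose an $R_i$-basis $x_1,\ldots,x_m$ of $L_i$. As $R$ acts on $X$ over $M'$, the scheme $Z(L)\cap M'$ is the intersection of the $m$ Cartier divisors $D_a=Z(x_a)\cap M'$. By Lemma \ref{lem:weights}, the vectors $x_a$ identify $E_L^\fix$ with $\omega^{\oplus m}$. By Proposition \ref{prop:conormal}, the $a$-th summand surjects onto the restriction of the line bundle $I_{D_a}$ to $Z(L)\cap M'$, and so is isomorphic to it. These isomorphisms are compatible with the maps to the conormal sheaf. Since $M'$ has dimension $m$, both parts of Proposition \ref{prop:koszul} apply.

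By part (2), the class $\vir(M',E_L^\fix)$ is a combination of closed points. On such a class $\lambda(E_L^\mov)$ and $\lambda(\cN)$ act by the scalars \eqref{scalar}, and these scalars are equal by Lemma \ref{lem:weights}. The contribution of $M'$ is therefore $\chi_g(\vir(M',E_L^\fix))$. Here $g$ acts trivially, so this is the ordinary Euler characteristic. By part (1) and Proposition \ref{prop:fixed}(3), it equals $\Int_{K_i/F_i}(L_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
A $g$-stable lattice is the same as a collection of $R_j$-lattices, so \eqref{Den} factors as
\[
\Den(X,L,g)=\prod_jP_j(X),
\]
where $P_j$ is the corresponding sum over the integral $R_j$-lattices containing $L_j$. Only the self-dual lattices contribute at $X=1$, so $P_j(1)=\nu_j$. This vanishes if $j$ is odd. If two indices are odd, both sides of Theorem \ref{A} are therefore zero.

Suppose $i$ is the only odd index. Then $f_i$ is odd, and $q=p^{f_i}$ satisfies $(-p)^{f_i}=-q$. Comparison with \eqref{CY} gives $P_i(X)=\Den_{K_i/F_i}(X^{f_i},L_i)$. By Theorem \ref{thm:LZ},
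\[
-\frac{d}{dX}\Big|_{X=1}\Den(X,L,g)=-P_i'(1)\prod_{j\ne i}\nu_j=f_i\cdot\Int_{K_i/F_i}(L_i)\prod_{j\ne i}\nu_j .
\]
Now apply Theorem \ref{thm:trace}.
\end{proof}

For the remaining proofs we record how \eqref{R} is reflected in eigenvalues. The homomorphisms $\tau:R\to\F$ extending $\varphi$ are distinguished by the values $\tau(g)$, and correspond to the homomorphisms $\prod\co_{F_i}\to\F$. Frobenius on the latter set corresponds to $\tau\mapsto\mathrm{Frob}\circ\tau\circ*$, which replaces $\tau(g)$ by $\tau(g)^{-p}$. Thus the eigenvalues of $g$ on the $\F_{p^2}$-space $R_i/pR_i$ form a single orbit of size $f_i$ under $\alpha\mapsto\alpha^{-p}$, and distinct indices give distinct orbits.

\begin{proof}[Proof of Theorem \ref{B}]
The Brauer trace of $g$ on the right side of the theorem is the sum of $\Br(g,\rho(L'))$ over the $g$-stable integral lattices $L'\supset L$. For such a lattice, the $R_i$-component of $\Omega(L')$ is free of rank $t_i(L')$ over $R_i/pR_i$. Lemma \ref{lem:DL}, with trivial unipotent part, gives
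\[
\Br(g,\rho(L'))=-\frac{d}{dX}\Big|_{X=1}\prod_i\prod_{a=0}^{t_i(L')-1}\Big(1-\big((-p)^aX\big)^{f_i}\Big).
\]
The product vanishes at $X=1$, because $L'$ is not self-dual. Multiplying it by a power of $X$ therefore does not change the derivative. Summing over $L'$ and using Theorem \ref{A}, we find that the two sides have the same Brauer traces.
\end{proof}

To define the element appearing in Theorem \ref{C}, replace $p$ in \eqref{type} by an indeterminate $\varpi$ with $\varpi^*=\varpi$. That is, set
\[
\Omega=\bigoplus_i\Omega_i,\qquad\Omega_i=\bigoplus_{a\in\mu_i}(R_i/pR_i)[\varpi]/(\varpi^a).
\]
Give the summand indexed by $a$ the form sending $(x,y)$ to the trace to $\F_{p^2}$ of the coefficient of $\varpi^{a-1}$ in $xy^*$. This makes $\Omega$ a nondegenerate hermitian space of dimension $N$. Choose $\delta\in\F_{p^2}^\times$ with $\delta^p=-\delta$, and put
\begin{equation}\label{gamma}
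\gamma(L,g)=g\cdot\frac{1+\delta\varpi}{1-\delta\varpi}\in\U(\Omega).
\end{equation}
The two factors are the semisimple and unipotent parts. When $g=1$ we get a unipotent element with the Jordan type specified in Theorem \ref{C}, and unipotent classes in $\U(\Omega)$ are determined by their Jordan types.

\begin{proof}[Proof of Theorem \ref{C}]
Write $\gamma=\gamma(L,g)$. The $\gamma$-stable subspaces of $\Omega$ are its $R[\varpi]$-submodules. By \eqref{strata} and Lemma \ref{lem:DL}, arguing as in the preceding proof, the Lefschetz number of $\gamma$ is
\[
-\frac{d}{dX}\Big|_{X=1}\prod_j\widetilde P_j(X),\qquad
\widetilde P_j(X)=\sum_{B}X^{\dim_{\F_p}B}\prod_{a=0}^{t(B)-1}\Big(1-\big((-p)^aX\big)^{f_j}\Big).
\]
Here $B$ runs over the isotropic $R_j[\varpi]$-submodules of $\Omega_j$, and $t(B)$ is the minimal number of generators of $B^\perp/B$ over $R_j[\varpi]$. The polynomial $P_j$ in the proof of Theorem \ref{A} is the same sum over the isotropic submodules of $L_j^\vee/L_j$. We compare the two.

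Suppose $f_j$ is odd. Choose a totally ramified extension $F'/F_j$ whose degree $e$ is at least as large as every part of $\mu_j$, and a uniformizer $\varpi$ of $F'$. Set $K'=\kk\otimes F'$. Then $\co_{K'}/(\varpi^e)\iso(R_j/pR_j)[\varpi]/(\varpi^e)$. Let $\Lambda$ be the hermitian $\co_{K'}$-lattice with Gram matrix $\mathrm{diag}(\varpi^a)_{a\in\mu_j}$. There is an isomorphism $\Lambda^\vee/\Lambda\iso\Omega_j$ respecting orthogonal complements of submodules, so \eqref{CY} gives
\[
\widetilde P_j(X)=\Den_{K'/F'}(X^{f_j},\Lambda).
\]
Hironaka's formula \cite{Hir} expresses the representation densities of unramified hermitian lattices in terms of their elementary divisors and the order of the residue field alone. These agree for $\Lambda$ and $L_j$, so $\widetilde P_j=P_j$.

Suppose $f_j$ is even. Then $L_j^\vee/L_j$ and $\Omega_j$ are each the sum of a module of type $\mu_j$ and its dual. Both $P_j(1)$ and $\widetilde P_j(1)$ therefore count the submodules of a module of type $\mu_j$ over a discrete valuation ring with residue field of order $p^{f_j}$. This number does not depend on the ring \cite[Chapter II]{Mac}.

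For an odd index $i$ we have $\widetilde P_i=P_i$ and $P_i(1)=0$, and all other factors have matching values at $X=1$. Hence $\prod P_j$ and $\prod\widetilde P_j$ have the same derivative there, and Theorem \ref{A} completes the proof.
\end{proof}

\appendix
\section{Deligne-Lusztig characters}\label{s:DL}

Let $\Omega$ be a nondegenerate hermitian space over $\F_{p^2}$ of dimension $t\ge1$. The classes of maximal tori of $\U(\Omega)$ are indexed by the partitions of $t$. Let $T$ correspond to the partition with one part. It is cyclic of order $p^t-(-1)^t$, and its elements are indexed by the $\alpha\in\F^\times$ with $\alpha^{(-p)^t}=\alpha$. The element indexed by $\alpha$ has eigenvalues
\[
\alpha,\ \alpha^{-p},\ \ldots,\ \alpha^{(-p)^{t-1}}.
\]
Write $R_\Omega$ for the integer-valued virtual character $R_T(1)$ of \cite{DL}.

\begin{lemma}\label{lem:DL}
Let $\gamma=su$ be the Jordan decomposition of an element of $\U(\Omega)$. Divide the eigenvalues of $s$ into orbits under $\alpha\mapsto\alpha^{-p}$. Let $f_i$ be the size of the $i$-th orbit, and let $r_i$ be the number of Jordan blocks of $u$ on any one eigenspace belonging to that orbit. Then
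\[
R_\Omega(\gamma)=-\frac{d}{dX}\Big|_{X=1}\prod_i\prod_{a=0}^{r_i-1}\Big(1-\big((-p)^aX\big)^{f_i}\Big).
\]
\end{lemma}

\begin{proof}
Centralizers of semisimple elements in the unitary group are connected, so two such elements are conjugate exactly when they have the same eigenvalues. By the character formula \cite[Theorem 4.2]{DL}, $R_\Omega(su)$ is a sum over the elements $x^{-1}sx$ of $T$ conjugate to $s$. The summand is the value at $u$ of the Green function of the centralizer of $s$ attached to the torus $xTx^{-1}$.

If there are at least two orbits, the sum is empty. The product vanishes to order at least two at $X=1$, so both sides are zero.

Suppose there is one orbit, of size $f$, and let $r$ be the number of Jordan blocks. Exactly $f$ elements of $T$ are conjugate to $s$. The centralizer is $\mathrm{GL}_{t/f}(\F_{p^f})$ if $f$ is even and $\U_{t/f}(\F_{p^f})$ if $f$ is odd. In either case $xTx^{-1}$ again corresponds to the partition with one part. For a general linear group over $\F_q$, the Green function of this torus takes the value $\prod_{a=1}^{r-1}(1-q^a)$ on a unipotent element with $r$ blocks \cite[III.7]{Mac}. For a unitary group one replaces $q$ by $-q$, by Ennola duality \cite{HS,Kaw}. Thus
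\[
R_\Omega(\gamma)=f\prod_{a=1}^{r-1}\big(1-(-p)^{fa}\big),
\]
which is the stated derivative.
\end{proof}

Finally, suppose the dimension of $\Omega$ is an odd integer $N$. By \cite[\S2]{Vol}, the variety $S_N$ has a $\U(\Omega)$-equivariant stratification indexed by the isotropic subspaces $B\subset\Omega$. The stratum indexed by $B$ is the Coxeter Deligne-Lusztig variety of $\U(B^\perp/B)$. The alternating sum of its compactly supported cohomology groups has character $R_{B^\perp/B}$. Additivity of Lefschetz numbers now gives, for every $\gamma\in\U(\Omega)$,
\begin{equation}\label{strata}
\sum_j(-1)^j\,\Tr\big(\gamma,H^j(S_N,\Q_\ell)\big)=\sum_{\substack{B\subset B^\perp\\ \gamma B=B}}R_{B^\perp/B}(\gamma).
\end{equation}

\end{document}
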